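\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\Vb}{\overline{\mathbb V}{}}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title[A complete system of Hodge--Riemann inequalities]{A complete system of inequalities from Hodge--Riemann relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, in every degree, the closure of the set of volume polynomials of nef classes in algebras with the K\"ahler package. It is cut out by an explicit family of sum-of-squares inequalities, and it consists of the volume polynomials of possibly infinite-dimensional Lefschetz modules. We then show that the set of quantum correlations is an affine section of this closure in degree four. Consequently, from degree four on and in sufficiently many variables, no finite system of polynomial inequalities describes the closure, and exact membership in it is undecidable.
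\end{abstract}
\maketitle

\section{Introduction}

Let $A=\bigoplus_{k=0}^dA^k$ be a finite-dimensional commutative graded $\R$-algebra, and let $\deg\colon A^d\to\R$ be an isomorphism for which the pairing $Q(a,b)=\deg(ab)$ is nondegenerate. The algebra has the \emph{K\"ahler package} with respect to a nonempty open convex cone $K\subseteq A^1$ if, for all $k\le d/2$ and $\ell_0,\dots,\ell_{d-2k}\in K$, the product $\Omega=\ell_1\cdots\ell_{d-2k}$ has two properties:
\begin{itemize}
\item[(HL)] multiplication by $\Omega$ is a bijection $A^k\to A^{d-k}$;
\item[(HR)] $(-1)^kQ(\Omega a,a)>0$ for every nonzero $a\in A^k$ with $\ell_0\Omega a=0$.
\end{itemize}
Elements of $K$ are \emph{ample} and elements of $\overline K$ are \emph{nef}. The intersection numbers of classes $\chi_1,\dots,\chi_n\in A^1$ are the $d$-th partial derivatives of their \emph{volume polynomial} $\frac1{d!}\deg(x_1\chi_1+\dots+x_n\chi_n)^d$. We write $\V^d_n$ for the set of volume polynomials of $n$ nef classes in all such algebras, and $\Vb^d_n$ for its closure. A form $F$ of degree $d$ is \emph{normalized} if $d!\,F(1,\dots,1)=1$.

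The relations (HR) for $k\le1$ say exactly that the volume polynomial is Lorentzian in the sense of Br\"and\'en and Huh \cite{BH20}; see \cite[\S5]{Zen26}. This describes $\V^d_n$ for $d\le3$. Zeng \cite{Zen26} recently derived further inequalities from the relations for $k=2$, and found strictly Lorentzian quartics that violate them. This raises the question of finding \emph{all} the inequalities that the K\"ahler package imposes. We answer it here.

Let $R=\R[X_1,\dots,X_n]$, let $K_R\subset R^1$ be the open positive orthant, and put $H=X_1+\dots+X_n$. We consider graded $R$-modules $M=\bigoplus_{k=0}^dM^k$ with an \emph{invariant form of degree $d$}. This means a symmetric bilinear form $Q$ such that $Q(fa,b)=Q(a,fb)$ for $f\in R$, and $Q(M^i,M^j)=0$ for $i+j\ne d$. We call $M$ a \emph{Lefschetz module} if it satisfies (HL) and (HR) for $K_R$. Unlike \cite{AHL25}, we allow $M$ to have infinite dimension. For $u\in M^0$ put
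\[
\vol_u(x)=\tfrac1{d!}\,Q\big((x_1X_1+\dots+x_nX_n)^du,u\big).
\]

A Lefschetz module carries a Hodge norm attached to $H$. For $d\ge2$ set
\[
c=5^{d(d-1)/2},\qquad \kappa(\epsilon)=(c/\epsilon)^{4d^3}.
\]
We will show that $\|X_i\|\le c$, and that
\begin{equation}\label{eq:HR}
(-1)^kQ(\Omega a,a)+\kappa(\epsilon)\|\ell_0\Omega a\|^2\ \ge\ \kappa(\epsilon)^{-1}\|a\|^2\qquad(a\in M^k)
\end{equation}
whenever all coefficients of $\ell_0,\dots,\ell_{d-2k}$ lie in $[\epsilon,1]$. A polynomial $g$ in the intersection numbers has a \emph{Hodge--Riemann certificate} if it is formally a sum of squared norms and of instances of these two inequalities. Definition \ref{def:cert} makes this precise.

\begin{theorem}\label{thm:main}
For every $d\ge2$ there is a constant $C$ such that the following are equivalent for every normalized form $F$ of degree $d$ in $n$ variables.
\begin{enumerate}
\item $F\in\Vb^d_n$.
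\item $F=\vol_u$ for a Lefschetz module $M$, possibly of infinite dimension, with $M^0=\R u$.
\item $g(F)\ge0$ for every polynomial $g$ that has a Hodge--Riemann certificate.
\item For every $0<\epsilon<1$ there is a form $G$ in at most $\exp((2n/\epsilon)^C)$ variables, whose apolar algebra has the K\"ahler package with respect to the positive orthant, such that $G(x_1,\dots,x_n,0,\dots,0)$ is normalized and its coefficients are within $\epsilon$ of those of $F$.
\end{enumerate}
Moreover, every polynomial that is strictly positive on the normalized forms in $\Vb^d_n$ has a Hodge--Riemann certificate. The set $\Vb^d_n$ is the closure of its interior, and every interior point is the volume polynomial of linearly independent ample classes in an algebra with the K\"ahler package.
\end{theorem}

The apolar algebra of $G$ is the ring of differential operators with constant coefficients modulo those that annihilate $G$. The forms $G$ in (4) are the $\lfloor d/2\rfloor$-Lorentzian polynomials of \cite{Zen26}, a notion that goes back to \cite{MMS25}. The main implication is (2)$\Rightarrow$(4). It starts with a module that has neither a product nor a bound on its dimension, and it produces a finite-dimensional algebra generated in degree one.

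Our second theorem shows that an infinite system is unavoidable. Fix $m,r\ge2$, and consider real arrays $p(a,b|s,t)$ with $1\le s,t\le m$ and $1\le a,b\le r$. Let $\mathcal S(m,r)$ be the affine space of arrays for which $\sum_ap(a,b|s,t)$ is independent of $s$, $\sum_bp(a,b|s,t)$ is independent of $t$, and $\sum_{a,b}p(a,b|s,t)=1$. Its nonnegative points are the \emph{no-signalling correlations}. The set $C_{qc}(m,r)$ of (commuting-operator) \emph{quantum correlations} consists of the arrays
\[
p(a,b|s,t)=\langle E_{sa}E'_{tb}\psi,\psi\rangle .
\]
Here $\psi$ is a unit vector in a Hilbert space, and $E_{sa},E'_{tb}$ are positive operators with $\sum_aE_{sa}=\sum_bE'_{tb}=1$ and $E_{sa}E'_{tb}=E'_{tb}E_{sa}$. Real and complex Hilbert spaces give the same set, and one may require the operators to be projections \cite{Fri12}.

\begin{theorem}\label{thm:quantum}
Let $n=2mr+2$. There is an injective affine map $p\mapsto F_p$, defined over $\mathbb Q$, from $\mathcal S(m,r)$ to the quartic forms in $n$ variables, such that
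\begin{enumerate}
\item $F_p$ is Lorentzian if and only if $p$ is a no-signalling correlation;
\item $F_p\in\Vb^4_n$ if and only if $p$ is a quantum correlation.
\end{enumerate}
\end{theorem}

\begin{example}
Let $m=r=2$ and $p(a,b|s,t)=\frac14\big(1+(-1)^{a+b+st}v\big)$. Then $F_p$ is Lorentzian exactly when $|v|\le1$. By Tsirelson's bound \cite{Cir80}, it lies in $\Vb^4_{10}$ exactly when $|v|\le1/\sqrt2$.
\end{example}

\begin{corollary}\label{cor:wild}
Fix $d\ge4$.
\begin{enumerate}
\item Neither $\V^d_n$ nor $\Vb^d_n$ is semialgebraic if $n\ge19$, or if $(d,n)=(4,18)$.
\item For each sufficiently large $n$, no algorithm decides whether a form with real algebraic coefficients belongs to $\Vb^d_n$.
\end{enumerate}
\end{corollary}

The bound on $d$ is sharp, since Lorentzian polynomials form a semialgebraic set. Approximate membership remains decidable. Indeed, by Theorem \ref{thm:main}(4) and quantifier elimination, the distance to the set of normalized forms in $\Vb^d_n$ can be computed to any precision.

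For mixed volumes of convex bodies, a description by an infinite list of inequalities and an undecidability theorem appear in the recent preprint \cite{HS26}. Volume polynomials of geometric origin satisfy inequalities that do not follow from the K\"ahler package, already in degree three; see \cite[\S2]{AHL25} and \cite{HMWX26}. The geometric realization problems are thus different from the one solved here.

Section \ref{sec:norms} proves \eqref{eq:HR}. Section \ref{sec:approx} constructs the finite-dimensional algebras, and Section \ref{sec:proof} completes the proof of Theorem \ref{thm:main}. Section \ref{sec:examples} treats the quartics $F_p$.

\subsection*{AI disclosure} This paper, including its proofs, was written by an AI system.

\section{Estimates for Hodge norms}\label{sec:norms}

The estimates of this section extend those of \cite[\S\S2--3]{Zen26}, which concern classes of degree one. They are algebraic relatives of the Hodge norm estimates for variations of Hodge structure \cite{Sch73,SS22}. We need constants that do not depend on $\dim M$.

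Let $M$ be a Lefschetz module of degree $d\ge0$, and let $\ell\in K_R$. For $k\le d/2$, let $P^k$ be the kernel of $\ell^{d-2k+1}$ on $M^k$. The Lefschetz decomposition
\[
M=\bigoplus_{k\le d/2}\ \bigoplus_{i=0}^{d-2k}\ell^iP^k
\]
follows from (HL) in any dimension. Define
\[
\theta_\ell(\ell^ip)=(-1)^k\ell^{d-2k-i}p\quad(p\in P^k),\qquad \langle a,b\rangle_\ell=Q(a,\theta_\ell b).
\]
By (HR) this is an inner product. The summands above are orthogonal, and $\ell^i$ is isometric on $P^k$ for $i\le d-2k$. Hence $\|\ell\|_\ell\le1$, the map $\theta_\ell$ is an isometric involution, and
\begin{equation}\label{eq:dual}
\|a\|_\ell=\sup_{b\ne0}\,|Q(a,b)|/\|b\|_\ell .
\end{equation}
These facts and the next lemma use (HL) and (HR) only for the powers of the single class $\ell$. We omit the subscript when $\ell=H$.

\begin{lemma}\label{lem:basic}
For $k\le d/2$ and $a\in M^k$,
\[
\|a\|_\ell^2\le(-1)^kQ(\ell^{d-2k}a,a)+2\|\ell^{d-2k+1}a\|_\ell^2 .
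\]
\end{lemma}
\begin{proof}
Write $a=\sum_{j\le k}\ell^{k-j}p_j$ with $p_j\in P^j$. The three terms are $\sum_j\|p_j\|_\ell^2$, $\sum_j(-1)^{k-j}\|p_j\|_\ell^2$ and $2\sum_{j<k}\|p_j\|_\ell^2$.
\end{proof}

For $x\in K_R$, give $M_x=M/\ker x$ the form $Q_x(a,b)=Q(xa,b)$. Since (HL) and (HR) are assumed in mixed form, $M_x$ is a Lefschetz module of degree $d-1$. For $k\le(d-1)/2$ we have $M_x^k=M^k$, and on this space the norms $\|\cdot\|_x$ of $M$ and of $M_x$ agree.

\begin{lemma}\label{lem:bound}
If $\ell\in K_R$ and $x,\ell-x\in\overline K_R$, then $\|x\|_\ell\le c_d:=5^{d(d-1)/2}$.
\end{lemma}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. By continuity we may assume that $x$ and $y=\ell-x$ lie in $K_R$. All norms in this proof are attached to $\ell$. For $z\in\{x,y\}$, factor multiplication by $z$ as
\[
M\xrightarrow{\ \rho_z\ }M_z\xrightarrow{\ \iota_z\ }M .
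\]
Let $r_k\in[0,\infty]$ be the larger of the squared norms of $\rho_x$ and $\rho_y$ on $M^k$. Let $g_k$ be the larger of the squared norms of $\iota_x$ on $M_x^k$ and $\iota_y$ on $M_y^k$, with $g_{-1}=0$. Since $Q(a,\iota_zb)=Q_z(\rho_za,b)$, equation \eqref{eq:dual} gives $r_k=g_{d-1-k}$.

Let $a\in M^k$ with $k\le(d-1)/2$. Apply Lemma \ref{lem:basic} in $M_x$ and in $M_y$, and add the results:
\[
\|\rho_xa\|^2+\|\rho_ya\|^2\le(-1)^kQ(\ell^{d-2k}a,a)+4r_{d-k}\|a\|^2 .
\]
Thus $r_k\le1+4g_{k-1}$. Next let $b\in M_z^k$ with $k+1\le d/2$. Lemma \ref{lem:basic} in $M$ gives
\[
\|\iota_zb\|^2\le|Q_z(\ell^{d-2k-2}zb,b)|+2g_{d-1-k}\|b\|^2 .
\]
By the induction hypothesis for $M_z$, we get $g_k\le c_{d-1}+2r_k$.

These two recursions bound the first $d$ terms of the sequence $r_0,g_0,r_1,g_1,\dots$, the $j$-th term being at most $5^{j-1}c_{d-1}$. By duality these terms include all nonzero $r_k$ and $g_k$. Hence $\|x\|\le\|\iota_x\|\|\rho_x\|\le5^{d-1}c_{d-1}=c_d$.
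\end{proof}

\begin{proposition}\label{prop:uniform}
Every Lefschetz module of degree $d\ge2$ satisfies $\|X_i\|\le c$ and \eqref{eq:HR}.
\end{proposition}
\begin{proof}
The first assertion is a case of Lemma \ref{lem:bound}. Put $\Lambda=c/\epsilon\ge5$, and let $\ell,\ell'$ have coefficients in $[\epsilon,1]$. We claim that
\begin{equation}\label{eq:compare}
\|a\|_\ell^2\le\Lambda^{2d^2}\|a\|_{\ell'}^2
\end{equation}
in every Lefschetz module of degree $e\le d$. Lemma \ref{lem:bound} gives $\|\ell\|_{\ell'}\le\Lambda$ and $\|\ell'\|_\ell\le\Lambda$. Let $u_k$ be the least constant by which each of the two squared norms bounds the other in degree $k$, with $u_{-1}=0$. By \eqref{eq:dual}, $u_k=u_{e-k}$. For $k\le e/2$, Lemma \ref{lem:basic} gives $u_k\le\Lambda^d+2\Lambda^{2d-2}u_{k-1}$. Therefore $u_k\le\Lambda^{2d(k+1)}\le\Lambda^{2d^2}$, which proves the claim.

Now pass from $M$ to $M_\Omega=M/\ker\Omega$ one factor at a time. Before descending along $\ell_i$, change to the norm attached to $\ell_i$; the descent then preserves norms in degrees at most $k$. At the end, change to the norm $|\cdot|$ attached to $\ell_0$. This uses \eqref{eq:compare} at most $d+1$ times. So in degrees at most $k$, the squares of $|\cdot|$ and $\|\cdot\|$ agree up to the factor $v=\Lambda^{2d^2(d+1)}$. By \eqref{eq:dual},
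\[
|\ell_0a|=\sup_{0\ne b\in M^{k-1}}|Q(\ell_0\Omega a,b)|/|b|\le\sqrt v\,\|\ell_0\Omega a\| .
\]
Lemma \ref{lem:basic} in $M_\Omega$, which has degree $2k$, now gives
\[
v^{-1}\|a\|^2\le(-1)^kQ(\Omega a,a)+2v\|\ell_0\Omega a\|^2 .
\]
Since $2v\le\kappa(\epsilon)$, this implies \eqref{eq:HR}.
\end{proof}

\section{Approximation by finite-dimensional algebras}\label{sec:approx}

A \emph{Hilbert module} of degree $d$ is a graded $R$-module $M=\bigoplus_{k=0}^dM^k$ with an invariant form of degree $d$, such that the powers of $H$ satisfy (HL) and (HR), the space $M$ is complete in the resulting norm, and the $X_i$ are bounded. Their Hilbert space adjoints are $X_i^*=\theta X_i\theta$.

Let $\Delta$ be the convex hull of $X_1,\dots,X_n$. For $\kappa\ge2$, we call $M$ \emph{$\kappa$-uniform} if $\|X_i\|\le\kappa$ for all $i$ and
\begin{equation}\label{eq:unif}
(-1)^kQ(H^{2j}\ell^{d-2j-2k}a,a)+\kappa\|H^{2j}\ell^{d-2j-2k+1}a\|^2\ge\kappa^{-1}\|a\|^2
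\end{equation}
for all $\ell\in\Delta$, all $j,k\ge0$ with $j+k\le d/2$, and all $a\in M^k$.

For $0\le t\le1$, let $M(t)$ be the space $M$ with $X_i$ acting as $X_i(t)=(1-t)X_i+tH/n$. This does not change $H$, and it preserves $\kappa$-uniformity because $X_i(t)\in\Delta$. It replaces a volume polynomial $F$ by
\[
F_{(t)}(x)=F\big((1-t)x+\tfrac tn(x_1+\dots+x_n)(1,\dots,1)\big).
\]
We also use the operator
\[
\Gamma_\delta F=\sum_{j\ge0}\frac1{j!}\Big(-\frac{\delta^2}2\sum_{i<n}(x_i-x_n)^2\Big)^j(\partial_1+\dots+\partial_n)^{2j}F .
\]
Its role resembles that of Nuij's smoothing of hyperbolic polynomials \cite{Nui68}. In this section $C,C_1,C_2$ denote constants that are at least $1$ and depend only on $d$, and $C$ may change from line to line.

\begin{proposition}\label{prop:approx}
Let $M$ be a $\kappa$-uniform Hilbert module of degree $d\ge2$ with $M^0=\R u\neq0$, and let $0<\delta\le(n\kappa)^{-C_1}$. Then $\Gamma_\delta\vol_u=G(x,0)$ for a form $G$ in at most $\exp(\delta^{-C})$ variables with the following property: the apolar algebra of $G$ has the K\"ahler package, and its standard generators are ample and linearly independent. The same holds for every form sufficiently close to $\Gamma_\delta\vol_u$.
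\end{proposition}

The proof has three steps. We find a finite-dimensional subspace that is almost a submodule, replace it by a free module, and extend the free module to an algebra.

\subsection{Almost invariant subspaces}
A subspace $M'$ of a Hilbert module is \emph{stable} if it is graded, finite-dimensional, and preserved by $H$ and $\theta$. It is then preserved by $H^*=\theta H\theta$. Hence it is the sum of the spaces $H^i(M'\cap P^k)$, and the orthogonal projection onto it commutes with $H$ and $\theta$. We call $M'$ \emph{$\eta$-invariant} if $\dist(X_ia,M')\le\eta\|a\|$ for all $i$ and all $a\in M'$.

The next proof adapts the idea behind Voiculescu's theorem on the homotopy invariance of quasidiagonality \cite{Voi91}.

\begin{lemma}\label{lem:cut}
Let $M$ be $\kappa$-uniform with $M^0=\R u\ne0$, and let $0<\eta<1$. Some $\kappa$-uniform module contains a stable $\eta$-invariant subspace $M'$ such that $M'^0=\R u'$, $\vol_{u'}=\vol_u$, and $\log\dim M'\le(n\kappa/\eta)^C$.
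\end{lemma}
\begin{proof}
Let $V_0=\R[H]u$, and let $V_{r+1}$ be the smallest stable subspace containing $V_r+\sum_iX_iV_r$. By the Lefschetz decomposition, a homogeneous vector lies in a stable subspace of dimension at most $(d+1)^2$. Hence $\dim V_{r+1}\le(n+1)(d+1)^2\dim V_r$. We may assume that $\bigcup V_r$ is dense in $M$. Let $\Pi_r$ be the projection onto $V_r\cap V_{r-1}^\perp$, with $V_r=0$ for $r<0$. Both $X_i$ and $X_i^*$ map $V_r$ into $V_{r+1}$, so $\Pi_rX_i\Pi_{r'}=0$ if $|r-r'|>1$.

Put $L=\lceil(14\kappa/\eta)^2\rceil$. Define $t_s=0$ for $s\le0$ and $t_s=\min(1,s/L^2)$ for $s\ge0$, and let $W_s=\sum_{s\le r<s+L}\Pi_r$. Consider the map
\[
J\colon V_{L^2}\longrightarrow\bigoplus_{-L<s\le L^2}M(t_s),\qquad Ja=L^{-1/2}(W_sa)_s .
\]
Its target is $\kappa$-uniform. Each $\Pi_r$ with $0\le r\le L^2$ occurs in exactly $L$ of these $W_s$, so $J$ is an isometry. It commutes with $H$ and $\theta$, so its image $M'$ is stable. The vector $u'=Ju$ is supported on the summands with $t_s=0$, which gives $\vol_{u'}=\vol_u$. The bound on $\dim M'$ follows from the bound on $\dim V_{L^2}$.

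Fix $i$, and put $Y=\sum_rX_i(t_r)\Pi_r=X_i+(H/n-X_i)\sum_rt_r\Pi_r$. Then $\|Y\|\le3\kappa$. Moreover $Y$ preserves $V_{L^2}$, because $X_i(1)=H/n$. For $a\in V_{L^2}$, the $s$-th component of $X_iJa-JYa$ is
\[
L^{-1/2}(X_i(t_s)-Y)W_sa+L^{-1/2}(YW_s-W_sY)a .
\]
We have $\|(X_i(t_s)-Y)W_sa\|\le2\kappa L^{-1}\|W_sa\|$, so the first terms have total norm at most $2\kappa L^{-1}\|a\|$. The commutator $YW_s-W_sY$ has norm at most $6\kappa$, and it kills the range of $\Pi_r$ unless $r\in\{s-1,s,s+L-1,s+L\}$. Each $r$ occurs in this way for at most four values of $s$. So the second terms have total norm at most $12\kappa L^{-1/2}\|a\|$. Thus $\dist(X_iJa,M')\le14\kappa L^{-1/2}\|a\|\le\eta\|a\|$.
\end{proof}

\subsection{Free modules}
Let $N$ be a finitely generated free $R$-module, graded in nonnegative degrees, with an invariant form $Q$ of degree $d$. For $\ell\in R^1$ and $k\le d/2$, put $B_k(a,b)=(-1)^kQ(\ell^{d-2k}a,b)$ on $N^k$. We say that $\ell$ \emph{polarizes} $Q$ if each $B_k$ is positive definite on the $B_k$-orthogonal complement of $\ell N^{k-1}$.

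Since $B_k(\ell a,\ell b)=-B_{k-1}(a,b)$, induction on $k$ gives an equivalent condition: each $B_k$ is nondegenerate, and it has as many negative eigenvalues as $B_{k-1}$ has positive ones. In particular, the condition is open in $(Q,\ell)$.

\begin{lemma}\label{lem:free}
For every $d\ge0$ there are $C_1,C_2$ with the following property. Let $M$ be $\kappa$-uniform, let $0<\delta\le(n\kappa)^{-C_1}$, and let $M'\subseteq M$ be stable and $\delta^{C_2}$-invariant. Put $P'=\bigoplus_k(M'\cap P^k)$. Then $R\otimes P'$ has an invariant form of degree $d$ that is polarized by every $\ell\in\Delta$ and satisfies $\vol_{1\otimes u}=\Gamma_\delta\vol_u$ for $u\in P'^0$.
\end{lemma}
\begin{proof}
\emph{Step 1: enlarging $M$.} For $j\le d/2$, let $M_j$ be $M/\ker H^{2j}$, with all degrees raised by $j$ and with the form $(-1)^jQ(H^{2j}a,b)$. It is a Hilbert module of degree $d$, in which the class of $a$ has norm $\|H^{2j}a\|$. Put $M_j=0$ for $j>d/2$, and form the orthogonal sum
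\[
\widehat M=\bigoplus_{\mu\in\mathbb Z_{\ge0}^{n-1}}M_{|\mu|}\,e_\mu ,
\]
where the symbols $e_\mu$ label the summands. On $\widehat M$ we still have $\|X_i\|\le\kappa$. Inequality \eqref{eq:unif} for $M$ with index $j$ is the same as \eqref{eq:unif} for $M_j$ with index $0$. Hence $\widehat M$ satisfies \eqref{eq:unif} with $j=0$.

For $i<n$, let $1_i$ be the $i$-th unit vector and define
\[
g_i(ae_\mu)=\sqrt{\mu_i+1}\;a\,e_{\mu+1_i}-\sqrt{\mu_i}\;H^2a\,e_{\mu-1_i}.
\]
These operators are well defined, have degree one, and have norm at most $2\sqrt d$. They are symmetric for $Q$, because of the signs $(-1)^j$. Before passing to the quotients $M_j$, we have $g_i=b_i^*-H^2b_i$, where $b_i^*$ and $b_i$ are the usual creation and annihilation operators. So the $g_i$ commute with each other and with $R$. Put
\[
\widehat X_i=X_i+\delta g_i\quad(i<n),\qquad \widehat X_n=X_n-\delta\sum_{i<n}g_i .
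\]
This is a new action $f\mapsto\hat f$ of $R$ on $\widehat M$, with $\widehat H=H$. For $\ell\in\Delta$ and $j\le d+1$ we have $\|\hat\ell^j-\ell^j\|\le\delta(n\kappa)^C$. If $C_1$ is large, it follows that
\begin{equation}\label{eq:hat}
(-1)^kQ(\hat\ell^{d-2k}a,a)+\kappa\|\hat\ell^{d-2k+1}a\|^2\ge(2\kappa)^{-1}\|a\|^2\qquad(a\in\widehat M^k,\ k\le d/2).
\end{equation}

Define $\iota\colon R\otimes P'\to\widehat M$ by $\iota(f\otimes p)=\hat f(pe_0)$, and pull $Q$ back along $\iota$. By the commutation relations, the $e_0$-component of $(\sum v_ig_i)^{2j}ue_0$ is $\frac{(2j)!}{2^jj!}(-\sum v_i^2)^jH^{2j}u$, and odd powers have no $e_0$-component. Taking $v_i=\delta(x_i-x_n)$ gives $\vol_{1\otimes u}=\Gamma_\delta\vol_u$.

\emph{Step 2: the image of $\iota$.} Put $\eta=\delta^{C_2}$. We write $\lesssim$ for an inequality up to a factor $\delta^{-C}$, where $C$ does not depend on $C_2$. Let $\widehat M'$ be the sum of the images of $M'$ in all summands of $\widehat M$, and let $\pi$ be the orthogonal projection onto it. This subspace is stable and is preserved by the $g_i$. The quotient maps $M\to M_j$ are contractions, and a class in the image of $M'$ has a representative in $M'$ of the same norm. Hence
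\begin{equation}\label{eq:almost}
\|(1-\pi)\widehat X_i\pi\|\le\eta .
\end{equation}

The monomials $H^iX^\mu$, with $\mu\in\mathbb Z_{\ge0}^{n-1}$, form a basis of $R$, which we declare orthonormal. For $k\le d/2$, define $\iota'\colon(R\otimes P')^k\to\widehat M'^k$ by
\[
\iota'(H^iX^\mu\otimes p)=H^i(\pi\widehat X_1)^{\mu_1}\cdots(\pi\widehat X_{n-1})^{\mu_{n-1}}(pe_0).
\]
By \eqref{eq:almost}, $\|\iota-\iota'\|\lesssim\eta$ in degree $k$. Furthermore,
\[
\iota'(H^iX^\mu\otimes p)=\delta^{|\mu|}\sqrt{\mu!}\;H^ip\,e_\mu+(\text{terms involving }e_\nu\text{ with }|\nu|<|\mu|).
\]
Since $k\le d/2$, the map $H^{2|\mu|}$ is isometric on $M^{k-|\mu|}$. So the $e_\mu$-component of $\widehat M'^k$ is isometric to $M'^{k-|\mu|}=\bigoplus_iH^iP'^{k-|\mu|-i}$. Thus $\iota'$ is block triangular with respect to $|\mu|$, and its diagonal part is the direct sum of the multiples $\delta^{|\mu|}\sqrt{\mu!}$ of surjective isometries. There are at most $d+1$ values of $|\mu|$, and $\|\iota'\|\lesssim1$. It follows that $\iota'$ is bijective with $\|\iota'^{-1}\|\lesssim1$. Therefore
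\[
\|\iota z-\iota'z\|\lesssim\eta\|\iota'z\|\qquad\big(z\in(R\otimes P')^k\big).
\]
Let $W$ be the image of $\iota$. If $C_2$ is large, then $\iota$ is injective in each degree $k\le d/2$, and every unit vector of either $W^k$ or $\widehat M'^k$ is at distance $\lesssim\eta$ from the other space.

\emph{Step 3: positivity.} Let $\ell\in\Delta$ and $k\le d/2$. Let $a\in W^k$ be a unit vector with $Q(\hat\ell^{d-2k+1}a,W^{k-1})=0$. Then $v=\theta\hat\ell^{d-2k+1}a$ is orthogonal to $W^{k-1}$ in the Hilbert space $\widehat M^{k-1}$. By Step 2 and \eqref{eq:almost}, $v$ is at distance $\lesssim\eta$ from $\widehat M'^{k-1}$, and hence from $W^{k-1}$. So $\|v\|\lesssim\eta$. For large $C_2$, inequality \eqref{eq:hat} gives $(-1)^kQ(\hat\ell^{d-2k}a,a)>0$. Thus $\ell$ polarizes the form on $R\otimes P'$.
\end{proof}

\subsection{From modules to algebras}
We use the following theorem of Cattani \cite[\S4]{Cat08}. Suppose that a finite-dimensional Poincar\'e duality algebra satisfies (HL) and (HR) for the powers of each single element of an open convex cone. Then it has the K\"ahler package with respect to that cone.

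\begin{lemma}\label{lem:algebra}
Let $d\ge2$, and let $P'$ be a finite-dimensional graded space in degrees $0,\dots,\lfloor d/2\rfloor$ with $P'^0=\R u\ne0$. Suppose that $R\otimes P'$ has an invariant form $Q$ of degree $d$ that is polarized by every $\ell\in\Delta$. Then $\vol_{1\otimes u}$, and every form sufficiently close to it, equals $G(x,0)$ for a form $G$ as in Proposition \ref{prop:approx}, in at most $n+d\dim P'$ variables.
\end{lemma}
\begin{proof}
For $e\ge0$, consider $\R[H]/(H^{e+1})$ with every $X_i$ acting as $H/n$. By Lemma \ref{lem:basic}, it is $\kappa$-uniform of degree $e$ for some $\kappa$. Apply Lemma \ref{lem:free} with $M'$ equal to the whole module. We obtain a linear functional $\phi_e$ on $R^e$ such that the form $\phi_e(ff')$ on $R$ is polarized by every $\ell\in\Delta$.

Choose a homogeneous basis $p_0=u,p_1,p_2,\dots$ of $P'$. For each $p_a$, introduce $\deg p_a$ new variables of degree one, and let $Z^{\nu_a}$ be their product. Different basis vectors receive disjoint sets of variables, and $\nu_0=0$. Call the exponents $\nu_a$ \emph{old} and all other exponents \emph{new}. Put $w(\mu)=\sum_i\mu_i(\mu_i-1)$, and set
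\[
q(\mu)=0\quad\text{if $\mu$ is old},\qquad q(\mu)=1+2w(\mu)\quad\text{if $\mu$ is new}.
\]
For $T>1$, define a linear functional $\deg_T$ on $R[Z]^d$ as follows, where $f\in R$:
\begin{align*}
\deg_T(fZ^{\nu_a+\nu_b})&=Q(f\otimes p_a,1\otimes p_b),\\
\deg_T(fZ^{2\mu})&=(-1)^{|\mu|}T^{2q(\mu)}\phi_{d-2|\mu|}(f)\qquad(\mu\text{ new}).
\end{align*}
It is zero on $fZ^\mu$ for all remaining exponents. The rules are consistent, because $\nu_a+\nu_b$ determines $\{a,b\}$, and all its entries are even only if $a=b$.

Consider the form $\deg_T(ab)$ on the free $R$-module with basis $T^{-q(\mu)}Z^\mu$, $|\mu|\le d/2$. This module agrees with $R[Z]$ in degrees at most $d/2$. On the old basis vectors the form is $Q$. On the summand generated by a new basis vector it is $(-1)^{|\mu|}\phi_{d-2|\mu|}(ff')$.

We claim that all other blocks tend to zero as $T\to\infty$. Let $\mu\ne\mu'$ be exponents that are not both old. If $\mu+\mu'=\nu_a+\nu_b$, the block has order $T^{-q(\mu)-q(\mu')}$, and the exponent is negative. If $\mu+\mu'=2\nu$ with $\nu$ new, then
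\[
w(\mu)+w(\mu')-2w(\nu)=\tfrac12\sum_i(\mu_i-\mu_i')^2\ge2 .
\]
Old exponents have $w=0$, so $q\ge2w$ in all cases. Hence $q(\mu)+q(\mu')\ge4w(\nu)+4>2q(\nu)$. This proves the claim.

The limiting form is an orthogonal sum of forms polarized by every $\ell\in\Delta$. Since $\Delta$ is compact, we can fix $T$ so large that $\deg_T$ has the same property. Let $A$ be the quotient of $R[Z]$ by the radical of the form $\deg_T(ab)$. It is a Poincar\'e duality algebra. As the $B_k$ are nondegenerate, $A^k=R[Z]^k$ for $k\le d/2$, and the powers of each $\ell\in\Delta$ satisfy (HL) and (HR). These properties persist on a convex open neighborhood of $\Delta$ in $A^1$. By Cattani's theorem, $A$ has the K\"ahler package with respect to the cone over that neighborhood.

For small $t>0$, the classes $X_i$ and $H+tZ_j$ form a basis of $A^1$ that consists of ample classes. Let $G$ be their volume polynomial. Its apolar algebra is $A$, and $G(x,0)=\vol_{1\otimes u}$. Finally, the argument is unaffected by a small change of $\deg_T$ on $R^d$, and such changes realize all nearby forms.
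\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Apply Lemma \ref{lem:cut} with $\eta=\delta^{C_2}$, then Lemma \ref{lem:free}, and then Lemma \ref{lem:algebra}. Since $n\kappa\le\delta^{-1}$, the number of variables is at most $\exp(\delta^{-C})$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first define the certificates. Their format follows the noncommutative Positivstellensatz of Helton and McCullough \cite{HM04} and its version for state polynomials \cite{KMVW23}.

Let $\mathcal A$ be the real unital $*$-algebra with generators $X_1,\dots,X_n,\Theta,\Pi_0,\dots,\Pi_d$ and the following relations. The $\Pi_k$ are self-adjoint orthogonal idempotents with sum $1$. With the convention $\Pi_{d+1}=0$,
\begin{gather*}
\Theta^*=\Theta,\qquad \Theta^2=1,\qquad \Theta\Pi_k=\Pi_{d-k}\Theta,\qquad X_i\Pi_k=\Pi_{k+1}X_i,\\
X_iX_j=X_jX_i,\qquad X_i^*=\Theta X_i\Theta,\qquad \Theta H^d\Pi_0=\Pi_0,
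\end{gather*}
and $\Pi_0w\Pi_0=\Pi_0w^*\Pi_0$ for every word $w$.

Every element of $\mathcal C=\Pi_0\mathcal A\Pi_0$ is self-adjoint, so $\mathcal C$ is a commutative algebra with unit $\Pi_0$. It contains the \emph{formal intersection numbers} $I_\mu=\Theta X^\mu\Pi_0$, for $|\mu|=d$. A polynomial $g$ in variables indexed by these $\mu$ has a value $g(I)\in\mathcal C$. It also has a value $g(F)=g((\partial^\mu F)_\mu)\in\R$ at each form $F$.

\begin{definition}\label{def:cert}
Let $\mathcal Q\subset\mathcal A$ be the set of finite sums of elements $w^*sw$, where $w\in\mathcal A$ and $s$ is one of
\[
1,\qquad c^2-X_i^*X_i,\qquad \Pi_k\big((-1)^k\Theta\Omega+\kappa(\epsilon)(\ell_0\Omega)^*(\ell_0\Omega)-\kappa(\epsilon)^{-1}\big)\Pi_k .
\]
Here $k\le d/2$, $0<\epsilon\le1$, the linear forms $\ell_0,\dots,\ell_{d-2k}$ have coefficients in $[\epsilon,1]$, and $\Omega=\ell_1\cdots\ell_{d-2k}$. A polynomial $g$ has a \emph{Hodge--Riemann certificate} if $g(I)\in\mathcal Q$.
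\end{definition}

The elements $w\in\mathcal A$ such that $N-w^*w\in\mathcal Q$ for some $N>0$ form a subalgebra. This follows from the identities
\begin{align*}
(v+w)^*(v+w)+(v-w)^*(v-w)&=2v^*v+2w^*w,\\
NN'-(vw)^*(vw)&=N(N'-w^*w)+w^*(N-v^*v)w .
\end{align*}
The subalgebra contains the generators, so it equals $\mathcal A$. Hence $\mathcal Q\cap\mathcal C$ is an Archimedean quadratic module of $\mathcal C$.

Let $\mathcal X$ be the set of algebra homomorphisms $\mathcal C\to\R$ that are nonnegative on $\mathcal Q\cap\mathcal C$. It is compact in the topology of pointwise convergence. Jacobi's representation theorem (\cite{Jac01}, \cite[Theorem 5.4.4]{Mar08}) says that an element of $\mathcal C$ lies in $\mathcal Q$ if it is strictly positive under every $\varphi\in\mathcal X$. For $\varphi\in\mathcal X$, let $F^\varphi$ be the normalized form with $\partial^\mu F^\varphi=\varphi(I_\mu)$.

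\begin{lemma}\label{lem:GNS}
A normalized form satisfies condition (2) of Theorem \ref{thm:main} if and only if it equals $F^\varphi$ for some $\varphi\in\mathcal X$.
\end{lemma}
\begin{proof}
Given $M$ as in (2), let $\Theta$ act as $\theta$ and $\Pi_k$ as the projection onto $M^k$. This is a $*$-representation of $\mathcal A$, and $\|u\|=1$. By Proposition \ref{prop:uniform}, the elements of $\mathcal Q$ act as positive operators. The algebra $\mathcal C$ acts on the line $M^0$ through some $\varphi\in\mathcal X$, and $F^\varphi=\vol_u$.

Conversely, let $\varphi\in\mathcal X$. The form $\langle a,b\rangle=\varphi(a^*b)$ on $\mathcal A\Pi_0$ is symmetric and positive semidefinite. Let $M$ be the Hausdorff completion. The algebra $\mathcal A$ acts on it by bounded operators, and $\mathcal Q$ acts by positive operators. Put $M^k=\Pi_kM$ and $Q(a,b)=\langle a,\Theta b\rangle$. Each $w\in\mathcal C$ has the same class as $\varphi(w)\Pi_0$. So $M^0$ is spanned by the class $u$ of $\Pi_0$, and $\vol_u=F^\varphi$.

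Inequality \eqref{eq:HR} holds for the Hilbert norm of $M$. Any finite set of elements of $K_R$ can be rescaled to have coefficients in some interval $[\epsilon,1]$, so (HR) follows. The same inequality shows that the self-adjoint operator $\Theta\Omega$ on $M^k$ satisfies $\|\Theta\Omega a\|\ge c'\|a\|$ for some $c'>0$. It is therefore invertible, which is (HL).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(2)$\Rightarrow$(4). Let $0<t<1$. By Proposition \ref{prop:uniform}, the completion of $M(t)$ is $\kappa$-uniform with $\kappa=\kappa(t/n)$. Put $\delta=(n\kappa)^{-C_1}\le t$, and define a linear operator on forms by $T_tF=\Gamma_\delta F_{(t)}$. It preserves the value at $(1,\dots,1)$. In the supremum norm on coefficients, $\|T_t-\mathrm{id}\|\le t(2n)^C$. The coefficients of $F$ lie in $[0,1]$. So Proposition \ref{prop:approx} with $t=\epsilon(2n)^{-C}$ gives (4).

(4)$\Rightarrow$(1). Each $G(x,0)$ lies in $\V^d_n$.

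(1)$\Rightarrow$(2). Nef classes are limits of ample classes. After rescaling the degree maps, $F$ is therefore a limit of normalized volume polynomials of ample classes. These satisfy (2), the module being the algebra itself. By Lemma \ref{lem:GNS} and the compactness of $\mathcal X$, condition (2) is closed.

We now know that the normalized forms in $\Vb^d_n$ are exactly the $F^\varphi$. Since $g(F^\varphi)=\varphi(g(I))$, condition (1) implies (3). By Jacobi's theorem, every $g$ that is strictly positive on these forms has a certificate. If $F\notin\Vb^d_n$, this applies to
\[
g(F')=\sum_{|\mu|=d}(\partial^\mu F'-\partial^\mu F)^2-\rho
\]
for small $\rho>0$, while $g(F)<0$. Thus (3) implies (1).

Finally, by Proposition \ref{prop:approx}, $T_t$ sends every nonzero element of $\Vb^d_n$ to an interior point of the set of volume polynomials of linearly independent ample classes. Since $T_t\to\mathrm{id}$ as $t\to0$, the interior of $\Vb^d_n$ is dense in it. If $F$ is an interior point, then $T_t^{-1}F\in\Vb^d_n$ for small $t$, and $F=T_t(T_t^{-1}F)$ has the asserted form.
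\end{proof}

\section{Analysis of the quartic examples}\label{sec:examples}

Let $U$ be the vector space generated by symbols $\chi_i$, where $i=(s,a)$ with $1\le s\le m$ and $1\le a\le r$, subject to the condition that $\alpha=\sum_a\chi_{sa}$ is independent of $s$. Then $U$ is the direct sum of $\R\alpha$ and the span of the vectors $\chi_i-\alpha/r$. Choose a rational symmetric form $(\cdot,\cdot)$ on $U$ that makes these summands orthogonal, has $(\alpha,\alpha)=1$, and is negative definite on the second summand. We take it so small on the second summand that all $(\chi_i,\chi_{i'})$ are positive. Let $U'$ be a copy of $U$, with $\gamma_j$ and $\beta$ in place of $\chi_i$ and $\alpha$.

The rule $p(\chi_{sa},\gamma_{tb})=p(a,b|s,t)$ identifies $\mathcal S(m,r)$ with the set of bilinear forms $p$ on $U\times U'$ that satisfy $p(\alpha,\beta)=1$. Let $(p,p)$ be the square of $p$ for the induced form on $(U\otimes U')^*$. Fix an integer $\omega$ with $\omega\ge|(p,p)|$ for all no-signalling correlations $p$. Define a quartic on $U\oplus U'\oplus\R\tau$ by
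\[
\Phi_p(x+y+w\tau)=\frac14(x,x)(y,y)-\frac{w^2}2\,p(x,y)+\frac{\omega w^4}{24}.
\]
Let $\epsilon>0$ be a small rational number, depending only on $m$, $r$ and the choices above. The $n=2mr+2$ vectors
\[
\chi_i,\qquad \gamma_j,\qquad \zeta_\pm=\alpha+\beta\pm\epsilon\tau
\]
define a surjection $\R^n\to U\oplus U'\oplus\R\tau$. We let $F_p$ be the pullback of $\Phi_p$. The map $p\mapsto F_p$ is affine, injective and defined over $\mathbb Q$. Note that the sum of the $n$ vectors is $(m+2)(\alpha+\beta)$.

\subsection{The Lorentzian property}
We prove Theorem \ref{thm:quantum}(1). By \cite[Theorem 2.25]{BH20}, a quartic is Lorentzian if and only if its coefficients are nonnegative, its support is M-convex, and each of its second partial derivatives has at most one positive eigenvalue. The quadratic form
\[
\partial_{\chi_i}\partial_{\gamma_j}\Phi_p=(\chi_i,x)(\gamma_j,y)-\tfrac12w^2p(\chi_i,\gamma_j)
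\]
has at most one positive eigenvalue exactly when $p(\chi_i,\gamma_j)\ge0$. So nonnegativity of $p$ is necessary.

Now let $p$ be nonnegative. A monomial of degree at least three in the $\chi$-variables, or in the $\gamma$-variables, does not occur in $F_p$. Every other monomial has a positive coefficient for $\epsilon=0$, and hence for small $\epsilon$, uniformly in $p$. This support is M-convex.

Up to exchanging $U$ and $U'$, three kinds of second derivatives remain. The first is $\partial_{\chi_i}\partial_{\chi_{i'}}\Phi_p=\frac12(\chi_i,\chi_{i'})(y,y)$, which has one positive eigenvalue. The derivatives along two of the $\zeta_\pm$ are small perturbations of
\[
\partial_{\alpha+\beta}^2\Phi_p=\tfrac12(x,x)+\tfrac12(y,y)+2(\alpha,x)(\beta,y)-w^2,
\]
which is nondegenerate with one positive eigenvalue. Finally, on the hyperplane $(\beta,y)=0$ we have
\[
\partial_{\chi_i}\partial_{\zeta_\pm}\Phi_p=\tfrac1{2r}(y,y)-\tfrac12w^2p(\chi_i,\beta)\mp\epsilon w\,p(\chi_i,y).
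\]
Since $0\le p(\chi_i,\gamma_j)\le p(\chi_i,\beta)\le1$, there is a constant $C$ independent of $p$ with $p(\chi_i,y)^2\le-C\,p(\chi_i,\beta)(y,y)$ on this hyperplane. So for small $\epsilon$ the form is negative semidefinite there. This proves (1).

\subsection{From Lefschetz modules to quantum correlations}
Suppose that $F_p\in\Vb^4_n$. By Theorem \ref{thm:main}, $F_p=\vol_u$ for a Lefschetz module $M$ with $M^0=\R u$. We will extract two commuting families of operators from $M$. In finite dimension their existence is suggested by the decomposition theorem of \cite{AHL25}; the argument below works in any dimension.

Denote the variables of $R$ by $\chi_i,\gamma_j,\zeta_\pm$, and put
\[
\alpha=\frac1m\sum_i\chi_i,\qquad \beta=\frac1m\sum_j\gamma_j,\qquad \tau=\frac{\zeta_+-\zeta_-}{2\epsilon},\qquad \zeta=\zeta_++\zeta_- .
\]
For $v\in R^1$ we have $\|vu\|^2=2Q(H^3vu,u)^2/Q(H^4u,u)-Q(H^2v^2u,u)$. So a linear form that annihilates $F_p$ annihilates $Ru$. In particular, the following identities hold on $Ru$, although they need not hold on $M$:
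\begin{equation}\label{eq:linear}
\sum_a\chi_{sa}=\alpha,\qquad \sum_b\gamma_{tb}=\beta,\qquad H=(m+2)(\alpha+\beta).
\end{equation}

For $v,v'\in\overline K_R$, the form $Q(vv'a,b)$ on $M^1$ has no two-dimensional positive definite subspace. For $v,v'\in K_R$ this follows from (HR) and $\dim M^4=1$, and it passes to limits. Hence:
\begin{itemize}
\item[($*$)] If $Q(vv'H^2u,u)>0$, then $Q(vv'a,b)$ is negative semidefinite on $\{a\in M^1:Q(vv'Hu,a)=0\}$. If moreover $a$ lies in this hyperplane and $Q(vv'a,a)=0$, then $vv'a=0$.
\end{itemize}
The hypothesis of ($*$) holds whenever $v$ is one of the $\chi_i,\gamma_j$ and $v'$ is one of the $\chi_i,\gamma_j,\zeta$.

Let $R_0=\R[\chi_i,\gamma_j]$ and $V=R_0^1u$, so that $Hu\in V$. Let $N$ be the orthogonal complement of $V$ in $M^1$ for the Hodge norm.

\begin{lemma}\label{lem:split}
$Q(N,R_0^3u)=0$.
\end{lemma}
\begin{proof}
The second part of ($*$) and the formula for $\Phi_p$ give $\chi_i\chi_{i'}\chi_{i''}u=0$. They also give $\chi_i\gamma_jxu=0$ for $x\in U$ with $(\chi_i,x)=0$. Therefore
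\[
\chi_i\chi_{i'}\gamma_ju=r\,(\chi_i,\chi_{i'})\,\chi_i\alpha\gamma_ju .
\]
The left side is symmetric in $i,i'$, and $(\chi_i,\chi_{i'})>0$. So $\chi_i\alpha\gamma_ju$ does not depend on $i$, and $\chi_i\chi_{i'}\gamma_ju=(\chi_i,\chi_{i'})\alpha^2\gamma_ju$. The same holds with $U$ and $U'$ exchanged. Thus $R_0^3u=(\alpha^2+\beta^2)V$ has dimension at most $\dim V$. By \eqref{eq:linear} it contains $H^2V$, so by (HL) it equals $H^2V$. Since $Hu\in V$, we have $H^2V=\theta V$. The lemma follows.
\end{proof}

On $N$, write $S_{vv'}(a,b)=-Q(vv'a,b)$. By Lemma \ref{lem:split}, \eqref{eq:linear} and ($*$), the form $S_{\chi_iv}$ is positive semidefinite when $v$ is one of the $\chi_{i'},\gamma_j,\zeta$. The sum of all these forms is $mS_{\alpha H}$. So they extend continuously to the Hausdorff completion $\cH$ of $N$ for the semi-inner product $[a,b]=S_{\alpha H}(a,b)$. Define positive operators $E_i$ on $\cH$, and a closed subspace $\cH_0$, by
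\[
[E_ia,b]=S_{\chi_iH}(a,b),\qquad \cH_0=\{a\in\cH:S_{\alpha\alpha}(a,a)=0\}.
\]
Define positive operators $E'_j$ on $\cH_0$ by $[E'_ja,b]=(m+2)S_{\alpha\gamma_j}(a,b)$ for $a,b\in\cH_0$.

\begin{lemma}\label{lem:commute}
Each $E_i$ preserves $\cH_0$, and $[E'_jE_ia,b]=(m+2)S_{\chi_i\gamma_j}(a,b)$ for $a,b\in\cH_0$. In particular, $E_i$ and $E'_j$ commute on $\cH_0$.
\end{lemma}
\begin{proof}
For $a,a'\in N$, put $z=\chi_ia-\alpha a'\in M^2$. Lemma \ref{lem:split} gives $Q(Hz,V)=0$. For $b\in N$ we have $Q(Hz,b)=-[E_ia-a',b]$, and $[b,b]\le c\|b\|^2$ by Lemma \ref{lem:bound}. By \eqref{eq:dual}, $\|Hz\|^2\le c\,[E_ia-a',E_ia-a']$. Now Lemma \ref{lem:basic} with $k=2$ gives
\[
\|\chi_ia-\alpha a'\|^2+S_{\chi_i\chi_i}(a,a)-2S_{\chi_i\alpha}(a,a')+S_{\alpha\alpha}(a',a')\le2c\,[E_ia-a',E_ia-a'] .
\]

Let $a\in\cH_0$, and apply this to sequences $a_\nu,a'_\nu\in N$ that converge in $\cH$ to $a$ and $E_ia$. The right side tends to zero. The forms $S_{\chi_i\chi_i}$ and $S_{\chi_i\alpha}$ are dominated by multiples of $S_{\alpha\alpha}$, so the second and third terms also tend to zero. Hence $S_{\alpha\alpha}(E_ia,E_ia)=0$ and $\|\chi_ia_\nu-\alpha a'_\nu\|\to0$.

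The first statement says that $E_ia\in\cH_0$. Pairing the second with $\gamma_jb$ gives $S_{\chi_i\gamma_j}(a,b)=S_{\alpha\gamma_j}(E_ia,b)$ for $b\in N$, and by continuity for $b\in\cH$. This is the asserted formula. It shows that the product of the self-adjoint operators $E'_j$ and $E_i$ on $\cH_0$ is self-adjoint, so they commute.
\end{proof}

Put $\xi=\tau u$. As $\Phi_p$ has no term linear in $w$, we have $Q(\xi,H^2V)=0$, and so $\xi\in N$. The formula for $\Phi_p$ also gives
\[
S_{\alpha\alpha}(\xi,\xi)=0,\qquad [\xi,\xi]=m+2,\qquad S_{\chi_i\gamma_j}(\xi,\xi)=p(\chi_i,\gamma_j).
\]
Thus $\psi=\xi/\sqrt{m+2}$ is a unit vector of $\cH_0$, and $[E_iE'_j\psi,\psi]=p(\chi_i,\gamma_j)$. Applying \eqref{eq:linear} to $\xi$ shows that $\sum_aE_{sa}\psi=\psi=\sum_bE'_{tb}\psi$.

It remains to make these sums equal to the identity. On $\cH_0$, let $\pi$ be the projection onto the common fixed space of the operators $\sum_aE_{sa}$, and define $\pi'$ in the same way from the $E'_{tb}$. Both projections fix $\psi$. By Lemma \ref{lem:commute}, each of $\pi,E_i$ commutes with each of $\pi',E'_j$. Therefore the operators
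\[
\pi E_{sa}\pi+\tfrac1r(1-\pi),\qquad \pi'E'_{tb}\pi'+\tfrac1r(1-\pi')
\]
together with $\psi$ exhibit $p$ as a quantum correlation.

\subsection{From quantum correlations to Hilbert modules}
Conversely, let $p\in C_{qc}(m,r)$ be given by $\psi$, $E_i$ and $E'_j$ on a real Hilbert space $\cH$. The operators define linear maps $E$ on $U$ and $E'$ on $U'$, with $E(\alpha)=E'(\beta)=1$. We imitate the cohomology of a product of two surfaces, with $\cH$ in the place of $H^1\otimes H^1$.

Let $B=\R\oplus U\oplus\R$ be the graded algebra defined by the form $(\cdot,\cdot)$, and let $B'$ be its copy. Take four copies $\cH_{ij}$ of $\cH$, for $i,j\in\{0,1\}$, and place $\cH_{ij}$ in degree $1+i+j$. Let $\mathcal N$ be their direct sum. Let $x\in U$ act by $E(x)\colon\cH_{0j}\to\cH_{1j}$, let $y\in U'$ act by $E'(y)\colon\cH_{i0}\to\cH_{i1}$, and let both act by zero elsewhere. This makes $\mathcal N$ a $(B\otimes B')$-module. We obtain an invariant form on it by pairing $\cH_{ij}$ with $\cH_{1-i,1-j}$ through minus the inner product. Define the orthogonal sum
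\[
M=(B\otimes B')\oplus\mathcal N\oplus\R e,
\]
where $e$ has degree two, $Q(e,e)=1$, and $U,U'$ act on $e$ by zero.

Put $\lambda=\sqrt{\omega-(p,p)}$. Define a $(B\otimes B')$-linear map $\tau_0$ of degree one by
\[
\tau_0f=f\psi\quad(f\in B\otimes B'),\qquad \tau_0\eta=\lambda\langle\eta,\psi\rangle e\quad(\eta\in\cH_{00}),
\]
where $\psi\in\cH_{00}$, and by zero on the other summands. Let $\tau$ act as $\tau_0+\tau_0^\dagger$, where $\dagger$ denotes the adjoint for $Q$. It commutes with $U$ and $U'$, so our $n$ vectors make $M$ an $R$-module with an invariant form.

Let $u=1\in B\otimes B'$. Then $\tau u=\psi$ and $\tau^2u=\lambda e+\tau_0^\dagger\psi$, where $\tau_0^\dagger\psi\in U\otimes U'$ represents the functional $-p$. Odd powers of $\tau$ send $u$ into $\mathcal N$, and
\[
Q\big((x+y)^2\tau^2u,u\big)=-2p(x,y),\qquad Q(\tau^4u,u)=\lambda^2+(p,p)=\omega .
\]
Hence $\vol_u=F_p$.

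\begin{lemma}\label{lem:tau}
Let $x-\alpha$ be a nonnegative combination of the $\chi_i$, and let $y-\beta$ be a nonnegative combination of the $\gamma_j$. Then the powers of $x+y$ satisfy (HL) and (HR) on $M$, and $\|\tau\|_{x+y}$ is bounded independently of $x$, $y$ and the chosen realization of $p$.
\end{lemma}
\begin{proof}
Put $|x|=(x,\alpha)\ge1$ and $|y|=(y,\beta)\ge1$. Multiplying $B^i\otimes B'^j$ by $|x|^{1-i}|y|^{1-j}$ preserves $Q$ and conjugates $x+y$ to $x/|x|+y/|y|$. The vectors $x/|x|$ and $y/|y|$ stay in compact subsets of the open Lorentz cones. Tensor products preserve (HL) and (HR) \cite[\S7]{AHK18}. So these properties hold on $B\otimes B'$, and for $f=\sum f_{ij}$ with $f_{ij}\in B^i\otimes B'^j$,
\[
\|f\|_{x+y}\asymp\sum_{i,j}|x|^{1-i}|y|^{1-j}|f_{ij}|,
\]
where $|f_{ij}|$ is a fixed norm and the implied constants are uniform.

The operators $E(x)$ and $E'(y)$ commute, with $1\le E(x)\le r|x|$ and $1\le E'(y)\le r|y|$. Applying $D_{ij}=E(x)^{1/2-i}E'(y)^{1/2-j}$ to $\cH_{ij}$ preserves $Q$ and conjugates $x+y$ to $\alpha+\beta$. For $\alpha+\beta$, the primitive classes in $\mathcal N$ are $\cH_{00}$ and the pairs $(\eta,-\eta)\in\cH_{10}\oplus\cH_{01}$, and (HL) and (HR) are immediate. Hence they hold for $x+y$, and
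\[
\Big\|\sum\eta_{ij}\Big\|_{x+y}\asymp\sum_{i,j}\|D_{ij}\eta_{ij}\|_{\cH} .
\]
Now $\|D_{ij}\|\le r|x|^{1-i}|y|^{1-j}$ and $D_{00}\ge1$. The map $\tau_0$ sends $B^i\otimes B'^j$ to $\cH_{ij}$ if $i,j\le1$, and to zero otherwise. So $\|\tau_0\|_{x+y}$ is uniformly bounded. By \eqref{eq:dual}, $\tau_0^\dagger$ has the same norm.
\end{proof}

Every element of $K_R$ acts as a positive multiple of some $\ell=x+y+w\tau$, with $x,y$ as in Lemma \ref{lem:tau} and $|w|\le\epsilon$. Apply Lemma \ref{lem:basic} to $x+y$ and perturb by $w\tau$. If $\epsilon$ is small, we obtain
\[
(-1)^kQ(\ell^{4-2k}a,a)+2\|\ell^{5-2k}a\|_{x+y}^2\ge\tfrac12\|a\|_{x+y}^2\qquad(a\in M^k,\ k\le2).
\]
The formulas in the proof of Lemma \ref{lem:tau} show that $M$ is a Hilbert module, and that $\|\cdot\|_{x+y}$ is uniformly equivalent to $\|\cdot\|_H$ on compact sets of $(x,y)$. So on each compact subset of $K_R$, inequality \eqref{eq:unif} with $j=0$ holds for some $\kappa$.

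The cases $j\ge1$ follow from
\[
Q\big((\alpha+\beta)^2\ell^2u,u\big)\ge6-2\epsilon^2>0 .
\]
For $k=0$ this is immediate. For $j=k=1$, the form $Q(H^2a,b)$ on $M^1$ is positive on $Hu$ and is minus the inner product on $(Hu)^\perp$. It is positive on $\ell u$, so it is uniformly negative on the hyperplane $H^2\ell a=0$. This gives \eqref{eq:unif} for large $\kappa$.

Thus for each $0<t<1$ the module $M(t)$ is $\kappa$-uniform for some $\kappa$. By Proposition \ref{prop:approx}, $\Gamma_\delta(F_p)_{(t)}\in\V^4_n$ for all small $\delta$. Letting $\delta\to0$ and then $t\to0$ gives $F_p\in\Vb^4_n$. This completes the proof of Theorem \ref{thm:quantum}.

\subsection{Consequences for the sets of volume polynomials}

\begin{proof}[Proof of Corollary \ref{cor:wild}]
Adding a variable on which a form does not depend does not affect membership, because the zero class is nef. Also, $F\in\Vb^4_n$ if and only if $x_0^{d-4}F\in\Vb^d_{n+1}$. In one direction, tensor with $\R[X_0]/(X_0^{d-3})$ and use Cattani's theorem. In the other, approximate by ample classes, descend $d-4$ times along $X_0$, and set $x_0=0$. Since the closure of a semialgebraic set is semialgebraic, it suffices to treat $\Vb^4_n$.

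For (1), we use the family of correlations studied in \cite{MPS21}. Let $p_\lambda\in\mathcal S(4,2)$ be the array in which all marginals of the outcome $1$ equal $\lambda/4$, and
\[
p_\lambda(1,1|s,s)=\lambda/4,\qquad p_\lambda(1,1|s,t)=\lambda(\lambda-1)/12\quad(s\ne t).
\]
By \cite{KRS02}, the scalar $\lambda$ is a sum of four projections on a nonzero Hilbert space if and only if it lies in
\[
\Sigma=\{2\}\cup\{2\pm2/j:j=1,2,\dots\},
\]
and the space can then be taken finite-dimensional. Such projections $P_s$ give a quantum correlation with $p(1,1|s,t)=\operatorname{tr}(P_sP_t)$, where $\operatorname{tr}$ is the normalized trace. Averaging over the permutations of the four indices gives $p_\lambda$.

Conversely, suppose that $p_\lambda$ is realized by projections. The defining equations give $\|(E_{s1}-E'_{s1})\psi\|^2=0$, and then $\|(\sum_sE_{s1}-\lambda)\psi\|^2=0$. The closed subspace generated from $\psi$ by the $E'_{t1}$ is therefore invariant under the $E_{s1}$, and $\sum_sE_{s1}=\lambda$ on it. So $\lambda\in\Sigma$.

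By Theorem \ref{thm:quantum}, $\{\lambda:F_{p_\lambda}\in\Vb^4_{18}\}=\Sigma$. This set is countably infinite, so $\Vb^4_{18}$ is not semialgebraic.

For (2), Fu, Miller and Slofstra \cite[Theorem 1.1]{FMS21} proved that, for fixed sufficiently large $m$ and $r$, no algorithm decides whether an array with real algebraic entries lies in $C_{qc}(m,r)$. Theorem \ref{thm:quantum} reduces this problem to membership in $\Vb^4_{2mr+2}$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item Theorem \ref{thm:main} determines the closure and the interior of $\V^d_n$. It does not say which boundary points are attained by finite-dimensional algebras.
\item We have not tried to minimize the number of variables in Corollary \ref{cor:wild}. In particular, we do not know whether $\Vb^4_3$, the setting of Zeng's example, is semialgebraic.
\end{enumerate}
\end{remark}

\end{document}
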